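\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{assumption}{Assumption}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[FBSDEs with supercritical random drift]{Forward-backward SDEs with supercritical random drift: a quenched invariance principle without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study forward-backward SDEs whose drift is a weakly coupled regularization of a random distribution of regularity below $-1$. The drift need not be divergence-free or a gradient, and its law need not be isotropic, symmetric or centred. The main result is a quenched invariance principle, with an algebraic rate, for Brownian motion in a small stationary drift that satisfies a concentration inequality. In dimension $d\ge3$ it covers Lipschitz functions of Gaussian fields with correlations $O(|x|^{-2-\gamma})$, $\gamma>0$, and the exponent $2$ is optimal. It also covers time-dependent fields in every dimension, and local functions of arbitrary independent variables for $d\ge5$. For these fields it removes the isotropy assumption from the theorems of Bricmont--Kupiainen and Sznitman--Zeitouni. We deduce a non-linear Feynman-Kac formula for the limit, in which both the diffusion matrix and the driver are renormalized.
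\end{abstract}
\maketitle

\section{Introduction}

This paper is about decoupled forward-backward stochastic differential equations (FBSDEs) whose drift approximates a very rough random distribution. Let $b:\R^{1+d}\to\R^d$ be a continuous stationary random field, which may be independent of time. For $\eta>0$ put
\begin{equation}\label{eq:beta}
b_\eta(t,x)=\frac1\eta\Big[b\Big(\frac t{\eta^2},\frac x\eta+\frac{vt}{\eta^2}\Big)-v\Big].
\end{equation}
The deterministic vector $v$ selects a moving frame, and finding it is part of the problem. We determine the limit as $\eta\to0$ of the system
\begin{equation}\label{eq:FBSDE}
\left\{\begin{array}{l}
X^\eta_s=x+\int_t^s b_\eta(r,X^\eta_r)\,\d r+W_s-W_t,\\[3pt]
Y^\eta_s=\Phi(X^\eta_T)+\int_s^Tf(r,X^\eta_r,Y^\eta_r,Z^\eta_r)\,\d r-\int_s^TZ^\eta_r\,\d W_r,\qquad s\in[t,T],
\end{array}\right.
\end{equation}
where $W$ is a $d$-dimensional Brownian motion independent of $b$. The function $u^\eta(t,x)=Y^\eta_t$ is the probabilistic solution of the semi-linear PDE
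\begin{equation}\label{eq:PDE}
\partial_tu^\eta+\tfrac12\Delta u^\eta+\nabla u^\eta\,b_\eta+f(t,x,u^\eta,\nabla u^\eta)=0,\qquad u^\eta(T)=\Phi.
\end{equation}

For an example, let $\mathsf b$ be a centred Gaussian vector distribution on $\R^d$ whose covariance is smooth away from the origin and homogeneous of degree $-2\beta$, with $1<\beta\le d/2$. Its regularity is just below $-\beta$, and white noise has $\beta=d/2$. If $b=\lambda\,\varrho*\mathsf b$ for a mollifier $\varrho$, then $\eta^{-1}b(\cdot/\eta)$ has the law of the weakly coupled regularization $\lambda\eta^{\beta-1}\varrho_\eta*\mathsf b$.

By scaling, the forward part of \eqref{eq:FBSDE} is the diffusion in a random environment
\begin{equation}\label{eq:SDE}
\d X_r=b(r,X_r)\,\d r+\d W_r,
\end{equation}
observed over times of order $\eta^{-2}$. Most of the work concerns this equation.

\vspace{7pt}
\emph{Literature review.}
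Issoglio and Jing \cite{IJ} solved FBSDEs with a drift of Sobolev regularity $-\beta$, $\beta<1/2$, using the forward theory of \cite{FIR}. Enhanced drifts with $\beta<2/3$ were treated in \cite{DD,CC} for the forward equation and in \cite{BPSV} for FBSDEs. Scaling is critical at $\beta=1$. At and beyond this value the theory relies on structure, usually on the condition $\operatorname{div}b=0$. See \cite{HZ,GP,CHZ}, and \cite{YY} for a weak coupling limit.

Structure matters just as much for the long-time behaviour of \eqref{eq:SDE}. For gradient and divergence-free fields the environment seen from the particle has an explicit invariant measure, and there is a well-developed theory \cite{KLO}. For general time-independent fields no such measure is known in advance, and the environment contains traps. Bricmont and Kupiainen \cite{BK} proved a central limit theorem for weakly disordered random walks in $d\ge3$, with independent transition probabilities whose law is invariant under the symmetries of the lattice. Sznitman and Zeitouni \cite{SZ} proved the quenched invariance principle for diffusions, under the analogous isotropy assumption and a finite range of dependence. Exit laws were studied in \cite{BZ}, and isotropy was weakened to reflection symmetry in \cite{BB,Ba}. These proofs are multiscale expansions in which symmetry cancels the mean drift generated at each scale. Environments without symmetry have been reached under other restrictions, such as a mean drift large enough to force ballistic motion \cite{Sz}, or several coordinates that do not feel the disorder \cite{BSZ}. For environments that mix in time see \cite{DKL,BK2,Comp}.

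\vspace{7pt}
\emph{Motivation.}
The distributional drifts of \cite{IJ} are meant to model transport by a turbulent velocity, given as a realization of a random field. The physics literature predicts that weak static disorder leaves diffusion normal when $d>2$ and the correlations decay faster than $|x|^{-2}$, see \cite{BG}. In the example above this is the whole supercritical range $\beta>1$. To our knowledge, the prediction had not been proved for general drifts with slowly decaying correlations. Even for short-range correlations, the known results need symmetry or a restriction of the kind just described.

\vspace{7pt}
\emph{Novelty and main results.}
The main result is Theorem \ref{th:forward}. It says that if $b$ is small and satisfies a concentration inequality, then there are a deterministic vector $v$ and a deterministic positive definite matrix $\Sigma$ such that, for almost every realization of $b$,
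\[
\Big(\frac{X_{rt}-v\,rt}{\sqrt t}\Big)_{0\le r\le1}\ \Longrightarrow\ \big(\Sigma^{1/2}W_r\big)_{0\le r\le1}\qquad\text{as }t\to\infty .
\]
The marginals converge at an algebraic rate. For small $\lambda$ the theorem applies in each of the following cases, where $\gamma>0$ is arbitrary.
\begin{itemize}
\item $d\ge3$ and $b=\lambda F(V)$, where $F$ is any Lipschitz map and $V$ is a continuous stationary Gaussian field with covariance $O((1+|x|)^{-2-\gamma})$.
\item $d\ge1$ and $b=\lambda F(V)$, where $V$ has covariance $O((1+|t|+|x|^2)^{-1-\gamma})$.
\item $d\ge5$, $|b|\le\lambda$, and $b$ is a stationary local function of independent variables with arbitrary laws, for instance of a Poisson point process.
\end{itemize}
The first statement is false for $\gamma=0$, because divergence-free fields with such correlations are superdiffusive \cite{ABK}. We do not treat large disorder, static fields in $d=2$, or general finite-range laws in $d=3,4$. In particular the theorem does not contain all of \cite{SZ}.

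The second result, Theorem \ref{th:FK}, identifies the limit of \eqref{eq:FBSDE} and \eqref{eq:PDE}. The Laplacian is replaced by $\Sigma:\nabla^2$, and the driver by
\begin{equation}\label{eq:fbar}
\bar f(t,x,Y,Z)=\int f(t,x,Y,ZN)\,\nu(\d N),
\end{equation}
where $\nu$ is a deterministic probability measure on $d\times d$ matrices.

The proof does not expand in the disorder. It is observed in \cite{IJ} that Girsanov's theorem cannot remove a distributional drift. We use it instead to compare two realizations of the drift, which are close to each other by concentration of measure. Together with a minimum principle, this controls fluctuations and traps in one step (Theorem \ref{th:conc}). The passage from a set of good environments of positive probability to almost all environments is modelled on an argument of Talagrand, used for directed polymers by Carmona and Hu \cite{CH}. The minimum principle is of Krylov--Safonov type. Superexponentially growing scales are used as in \cite{SZ}, and the use of BSDEs in homogenization goes back to \cite{BHP,Pa}.

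\vspace{7pt}
\emph{Organization of the paper.}
Section \ref{sc:prelim} contains the assumptions and examples. Section \ref{sc:conc} proves the concentration of quenched expectations. The forward equation is treated in Section \ref{sc:forward} and the FBSDE in Section \ref{sc:FBSDE}.

\section{Preliminaries}\label{sc:prelim}

Points of $\R^{1+d}$ are written $z=(s,y)$. Put $Q_z=z+[0,1]^{1+d}$ and $Q=Q_0$. For an array $\alpha=(\alpha_w)$ indexed by $w=(k,j)\in\ZZ\times\ZZ^d$, let $\|\alpha\|_{q,p}$ be the $\ell^q$ norm in $k$ of the $\ell^p$ norm in $j$. We fix $p,q\in[1,\infty]$ with
\[
\kappa:=\min\Big\{1,\ \frac d{2p}+\frac1q-1\Big\}>0,
\]
and write $\|\alpha\|_*=\|\alpha\|_{q',p'}$, where $p',q'$ are the conjugate exponents.

\medskip
\noindent\textbf{Standing Assumption.} {\em The random field $b=b^\omega$ is continuous, and its law is invariant under the translations of $\R^{1+d}$. For some $\ep\in(0,1]$ the following hold.
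\begin{itemize}
\item[(A1)] $\EE\sup_Q|b|\le\ep$.
\item[(A2)] If $u\ge1$ and $\PP(B)\ge e^{-u}$, there is an event $B^+$ with $\PP(B^+)\ge9/10$ and the following property. For every $\omega'\in B^+$ and every summable array $\alpha\ge0$ there is $\omega\in B$ such that
\[
\sum_w\alpha_w\sup_{Q_w}|b^\omega-b^{\omega'}|^2\le\ep^2u\,\|\alpha\|_*.
\]
\end{itemize}}

\begin{proposition}\label{pr:examples}
In both of the following cases {\rm(A1)} and {\rm(A2)} hold with $\ep=C\lambda$, where $C$ does not depend on $\lambda>0$.
\begin{itemize}
\item[(i)] $b=\lambda F(V)$, where $F$ is Lipschitz and $V$ is a continuous, centred, stationary Gaussian vector field. Its covariance $R$ satisfies $\|\bar R\|_{q,p}<\infty$, where $\bar R_w=\sup_{|z-w|_\infty\le1}|R(z)|$.
\item[(ii)] $d\ge5$, $(p,q)=(2,\infty)$, $|b|\le\lambda$, and $b$ does not depend on time. Its restriction to $j+[0,1]^d$ is a function of $(\omega_i)_{|i-j|\le L}$, where $L$ is fixed and $(\omega_i)_{i\in\ZZ^d}$ are independent variables in a Polish space.
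\end{itemize}
\end{proposition}

\begin{proof}
(i) Property (A1) follows from Fernique's theorem. Let $\mathcal K$ be the unit ball of the Cameron--Martin space of $V$, and let $\mathsf N$ be the standard normal distribution function. By Borell's inequality \cite{Bo}, the set $B+r\mathcal K$ has inner measure at least $\mathsf N(\mathsf N^{-1}(\PP(B))+r)$. This exceeds $9/10$ for $r=C\sqrt u$.

Let $h\in\mathcal K$, and let $z_w$ be a maximum point of $|h|$ in $Q_w$. For a finitely supported array of vectors $c_w$, Young's convolution inequality gives
\[
\Big|\sum_wc_w\cdot h(z_w)\Big|^2\le\EE\Big|\sum_wc_w\cdot V(z_w)\Big|^2\le\sum_{w,w'}|c_w||c_{w'}|\bar R_{w-w'}\le\|\bar R\|_{q,p}\|c\|^2_{(2q)',(2p)'}.
\]
By duality, $\|(\sup_{Q_w}|h|^2)_w\|_{q,p}\le\|\bar R\|_{q,p}$. H\"older's inequality now gives (A2).

(ii) We use Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Ta}. In a finite product space, outside a set of $\omega'$ of probability at most $e^{-r^2/4}/\PP(B)$, it gives
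\[
\inf_{\omega\in B}\sum_i\tilde\alpha_i\one_{\{\omega_i\ne\omega_i'\}}\le r\|\tilde\alpha\|_{\ell^2}\qquad\text{for all }\tilde\alpha\ge0.
\]
Apply this with $r=4\sqrt u$ to the projections of $B$ on an increasing sequence of finite sets of coordinates. The resulting events decrease to an event $B^+$ of probability at least $1-e^{-3}$. If $\omega'\in B^+$ and $\tilde\alpha$ is summable, the remaining coordinates contribute arbitrarily little. So the full sum is at most $5\sqrt u\|\tilde\alpha\|_{\ell^2}$ for some $\omega\in B$. Take $\tilde\alpha_i=\sum_k\sum_{|j-i|\le L}\alpha_{k,j}$, and use $\|\tilde\alpha\|_{\ell^2}\le C\|\alpha\|_{1,2}$ and $|b^\omega-b^{\omega'}|\le2\lambda$.
\end{proof}

\noindent\textbf{Example.} If $d\ge3$ and $|R(t,x)|\le C(1+|x|)^{-2-\gamma}$, take $q=\infty$ and $p$ slightly below $d/2$. If $d\ge1$ and $|R(t,x)|\le C(1+|t|+|x|^2)^{-1-\gamma}$, take $p=q$ slightly below $(d+2)/2$. This gives the first two cases of the Introduction.

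\medskip
Call a continuous field $b$ \emph{tame} if $\sup_z|b(z)|/\log(2+|z|)<\infty$. For tame $b$, equation \eqref{eq:SDE} has a unique strong solution from each point, by \cite{Ve} and localization. We write $P^b_z$ and $E^b_z$, or just $P_z$ and $E_z$, for the law and expectation of the solution started from $y$ at time $s$. This is a strong Markov family. Let $b,b'$ be tame and put
\[
D=E_z^{b'}\int_s^{s+t}|b-b'|^2(r,X_r)\,\d r .
\]
By Girsanov's theorem the two laws on $[s,s+t]$ are equivalent, and the relative entropy of $P^{b'}_z$ with respect to $P^b_z$ is $D/2$. For every event $A$ determined by the path on $[s,s+t]$, Pinsker's inequality and the entropy inequality therefore give
\begin{equation}\label{eq:entropy}
|P^b_z(A)-P^{b'}_z(A)|\le D^{1/2},\qquad P^{b'}_z(A)\log\frac1{P^b_z(A)}\le\frac D2+\log2 .
\end{equation}

Let $\Omega_t$ be the event that $|b(z)|\le\log(t+|z|)$ for all $z$. These events increase with $t$.

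\begin{lemma}\label{lm:crude}
\begin{itemize}
\item[(i)] We have $\EE\sup_z|b(z)|/\log(2+|z|)\le C\ep$. For each $k$, $\PP(\Omega_t^c)\le t^{-k}$ once $t$ exceeds a constant depending on $k$ and $d$.
\item[(ii)] Let $t$ be large and $|z|\le4t^2$. Let $\varpi$ be the maximum of $|X_r-X_{r'}|$ over $r,r'\in[s,s+2t]$ with $|r-r'|\le t^{1/4}$. On $\Omega_t$,
\[
P_z\Big(\sup_{s\le r\le s+2t}|(r,X_r)-z|>t^2\Big)\le e^{-t},\qquad (E_z\varpi^2)^{1/2}\le Ct^{1/4}\log t.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $u\ge1$ and $B=\{\sup_Q|b|>\ep(2+\sqrt u)\}$. If $\PP(B)\ge e^{-u}$, then by (A1) the event $B^+$ contains an environment with $\sup_Q|b|\le2\ep$. Applying (A2) to $\alpha=\one_{\{0\}}$ gives a contradiction. Thus $\PP(B)<e^{-u}$. Both claims follow by a union bound over the cubes $Q_w$.

(ii) Let $S$ and $W^*$ be the maxima of $|X_r-y|$ and $|W_r-W_s|$ on $[s,s+2t]$. Along the path the drift is at most $\log(5t^2+S)\le\log(5t^2)+S/(5t^2)$. Hence $S\le4t\log(5t^2)+2W^*$. The claims follow from the usual bounds on the maximum and the modulus of continuity of Brownian motion.
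\end{proof}

In particular $b$ is almost surely tame, and we discard the exceptional set.

\medskip
\noindent\textbf{Notation.} We use the exponents
\[
c=\frac\kappa{200},\qquad a=\frac c8,\qquad \mu=\frac a{4(d+3)}.
\]
Choose $\theta\in(0,a/24]$ small and an integer $k_0$ large so that, with $\rho=1-2\mu-4\theta$,
\begin{equation}\label{eq:choice}
d\mu\,\frac{1-\rho^{k_0}}{1-\rho}>\frac d2-\frac\kappa4 .
\end{equation}
This is possible because the left side tends to $d/2$. Put $K=20d\rho^{-k_0}$. In Sections \ref{sc:conc} and \ref{sc:forward}, constants $C$ depend only on $d,p,q$. We take $t_0$ large in terms of $d,p,q$, so that for $t\ge t_0$ constants and powers of $\log t$ are absorbed by the positive powers of $t$ that occur below. Then we set
\[
u_0=2t_0^{(1+a)\rho^{-k_0}},\qquad C_*=u_0^{d/2}.
\]
Finally we take $\ep_0$ small in terms of all these, and assume $\ep\le\ep_0$ from now on. The choice of $t_0$ will not depend on $C_*$ or $\ep_0$.

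\section{Concentration of quenched expectations}\label{sc:conc}

\subsection{Some heuristic comments}
Let $\varphi(z)$ be the $P_z$-expectation of a macroscopic function of the path over a time $t$. Then $\varphi$ is almost harmonic over the much shorter time $\tau=t^{1/4}$. With probability of order one, the environment is such that the particle spreads out diffusively and finds, at time $\tau$, a value of $\varphi$ above the median. By (A2), all environments outside a set of polynomially small probability are close to one of this kind.

Changing the environment has two effects. After time $\tau$ the particle is too spread out to notice the change. Before time $\tau$ the entropy cost is of order $\ep^2\log t$, so probabilities drop at most by a small power of $t$. Thus the particle has a fair chance to reach the median from every point, even from inside a trap. The minimum principle then keeps $\varphi$ from falling much below the median. We now make this precise.

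\subsection{The concentration theorem}
Put
\[
\Pi(u)=\sup_{u\le r\le2u}\ \sup_{x\in\R^d}P_0\big(X_r\in x+[0,1]^d\big).
\]
The only input needed from smaller scales is the bound
\begin{equation}\label{eq:Pi}
\EE\,\Pi(u)\le C_*u^{-d/2+\kappa/4}\qquad\text{for }1\le u\le2t .
\end{equation}

\begin{definition}
An {\em observable at scale $t$} is a measurable function $\varphi^b(z)\in[0,1]$ of a tame field $b$ and a point $z$, such that $\varphi^b(z+z')=\varphi^{b(z+\cdot)}(z')$ and the following hold.
\begin{itemize}
\item[(O1)] On $\Omega_t$, $|\varphi(z)-E_z\varphi(s+r,X_{s+r})|\le t^{-1/5}$ for $|z|\le4t^2$ and $0\le r\le t^{1/4}$.
\item[(O2)] If $E^{b'}_z\int_s^{s+t}|b-b'|^2(r,X_r)\,\d r\le t^{-\kappa/10}$, then $|\varphi^b(z)-\varphi^{b'}(z)|\le t^{-2c}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{th:conc}
Let $t\ge t_0$ and assume \eqref{eq:Pi}. For every observable $\varphi$ at scale $t$ there is a deterministic number $m$ such that, outside an event of probability $t^{-3K/2}$,
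\[
|\varphi(z)-m|\le t^{-c}\qquad\text{for all }|z|\le t^3 .
\]
\end{theorem}

\begin{proof}
Let $\tau=t^{1/4}$. Let $m$ be a median of $\varphi(\tau,X_\tau)$ under the joint law $\PP(\d\omega)P_0^{b^\omega}$ of the environment and the path.

\emph{Step 1: the occupation measure.} Define a random summable array by
\[
\alpha_w=E_0\int_0^{2t}(1+r)^{\kappa/2}\,\one_{\{(r,X_r)\in w+[0,1)^{1+d}\}}\,\d r .
\]
Let $u\le2t$ be a power of $2$ and let $u\le k<2u$. Then $\sum_j\alpha_{k,j}\le Cu^{\kappa/2}$ and $\sup_j\alpha_{k,j}\le Cu^{\kappa/2}\Pi(u)$. So these values of $k$ contribute at most $Cu^{\kappa/2+1-1/q}\Pi(u)^{1/p}$ to $\|\alpha\|_*$. By Jensen's inequality, \eqref{eq:Pi} and the definition of $\kappa$, this has expectation at most $CC_*u^{-\kappa/4}$. The row $k=0$ contributes at most $2$. Hence $\|\alpha\|_*\le CC_*$ with probability at least $9/10$.

\emph{Step 2: reaching the median.} We claim that the event
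\[
B=\Big\{P_0\big(\varphi(\tau,X_\tau)\ge m-t^{-2c}\big)<t^{-1/10}\Big\}
\]
has probability less than $t^{-4K}$. Suppose not, and take $B^+$ from (A2) with $u=4K\log t$.

The random variable $P_0(\varphi(\tau,X_\tau)\ge m)$ has mean at least $1/2$, so it is at least $1/4$ with probability at least $1/3$. Since $1/3>2/10$, there is an environment $b'$ in $B^+$ for which
\[
P_0^{b'}\big(\varphi^{b'}(\tau,X_\tau)\ge m\big)\ge\tfrac14\qquad\text{and}\qquad\|\alpha\|_*\le CC_*.
\]
Apply (A2) to the array $\alpha$ of this environment. As $\ep_0$ is small, we obtain an environment $b$ in $B$ with
\begin{equation}\label{eq:cost}
E_0^{b'}\int_0^{2t}(1+r)^{\kappa/2}|b-b'|^2(r,X_r)\,\d r\le4KCC_*\ep^2\log t\le\frac{\log t}{100}.
\end{equation}

By the Markov property and \eqref{eq:cost}, the quantity $E^{b'}_{(\tau,X_\tau)}\int_\tau^{\tau+t}|b-b'|^2\,\d r$ has $P^{b'}_0$-mean at most $t^{-\kappa/8}\log t$. So it exceeds $t^{-\kappa/10}$ with probability at most $1/8$. By (O2), the event
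\[
A=\{\varphi^b(\tau,X_\tau)\ge m-t^{-2c}\}
\]
has $P^{b'}_0(A)\ge1/8$. Now \eqref{eq:entropy} and \eqref{eq:cost} give $P_0^b(A)\ge2^{-8}t^{-1/25}\ge t^{-1/10}$. This contradicts the fact that $b$ lies in $B$, and proves the claim.

The grid $\Lambda=\{z\in t^{-8}\ZZ^{1+d}:|z|\le3t^2\}$ has at most $Ct^{10(d+1)}\le Ct^K$ points. By stationarity, outside an event of probability $t^{-2K}$, the event $\Omega_t$ occurs and
\begin{equation}\label{eq:hit}
P_z\big(\varphi(s+\tau,X_{s+\tau})\ge m-t^{-2c}\big)\ge t^{-1/10}\qquad\text{for all }z\in\Lambda .
\end{equation}
Fix such an environment.

\emph{Step 3: the minimum principle.} First let $|z|,|z'|\le3t^2$ and $|z-z'|\le(d+1)t^{-8}$, and put $s_1=s+t^{-4}$. By \eqref{eq:entropy} with $b'=0$, the laws of $X_{s_1}$ under $P_z$ and $P_{z'}$ are within $Ct^{-2}\log t$ in total variation of the corresponding Brownian laws. These two Gaussian laws are within $Ct^{-4}$ of each other. So (O1) gives
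\begin{equation}\label{eq:cont}
|\varphi(z)-\varphi(z')|\le3t^{-1/5}.
\end{equation}

Let $\psi(z)=\varphi(z)+t^{-2}|z|$ and $\psi_*=\inf\psi$. We have $\psi_*\le1$, and $\psi(z)>2$ for $|z|>2t^2$. By \eqref{eq:cont} there is therefore a point $z\in\Lambda$ with $\psi(z)\le\psi_*+4t^{-1/5}$. Since $\psi-\psi_*\ge0$ everywhere, \eqref{eq:hit}, (O1) and Lemma \ref{lm:crude}(ii) give
\[
t^{-1/10}\big(m-t^{-2c}-\psi_*\big)\le E_z\big[\psi(s+\tau,X_{s+\tau})-\psi_*\big]\le6t^{-1/5}.
\]
Thus $\varphi\ge\psi_*-Ct^{-2}\ge m-t^{-c}$ on $Q$.

The same argument for the observable $1-\varphi$, with median $1-m$, gives the upper bound. A union bound over $Ct^{3(d+1)}$ translates of $Q$ completes the proof.
\end{proof}

\subsection{Two classes of observables}
In the next lemma the space $C([0,t];\R^d)$ carries the supremum norm. The second class is needed only for the backward equation.

\begin{lemma}\label{lm:obs}
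For $t\ge t_0$ the following are observables at scale $t$.
\begin{itemize}
\item[(i)] $\varphi(z)=E_zG(X_{s+\cdot}-y)$, where $G:C([0,t];\R^d)\to[0,1]$ is $t^{-1/2}$-Lipschitz.
\item[(ii)] $\varphi(z)=t^{-1}E_z\int_s^{s+t}g(\zeta_r)\,\d r$. Here $g:\R^{d\times d}\to[0,1]$ and $\Xi:C([0,t];\R^d)\to\R^d$ are $1$-Lipschitz, $|\Xi|\le t^{1/2+\theta}$, and $\zeta$ is defined by the martingale representation
\[
\Xi(X_{s+\cdot}-y)=E_z\Xi(X_{s+\cdot}-y)+\int_s^{s+t}\zeta_r\,\d W_r .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $r\le t^{1/4}$, the paths $X_{s+\cdot}-y$ and $X_{s+r+\cdot}-X_{s+r}$ differ by at most $2\varpi$ on $[0,t]$. In case (i), the Markov property and Lemma \ref{lm:crude}(ii) then give (O1), and \eqref{eq:entropy} gives (O2).

In case (ii), consider the integrands attached to these two paths, extended by zero. By It\^o's isometry they differ by at most $2(E_z\varpi^2)^{1/2}$ in $L^2(P_z\otimes\d r)$. By the Markov property, the difference in (O1) is then at most $2t^{-3/4}+2t^{-1/2}(E_z\varpi^2)^{1/2}\le t^{-1/5}$.

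For (O2) put $h=b-b'$, $\delta=t^{-\kappa/10}$ and $\ell=t^{1/2+\theta}$. We work on path space and mark the objects attached to $b'$ with a prime. Let $\mathcal M$ and $\mathcal M'$ be the martingales with terminal value $\Xi$ under $P=P^b_z$ and $P'=P_z^{b'}$. They are bounded by $\ell$. Since $\d W=\d W'-h\,\d r$,
\[
\d(\mathcal M-\mathcal M')=(\zeta-\zeta')\,\d W'-\zeta h\,\d r .
\]
Let $\sigma$ be the first time at which $\int_s^\sigma|h|^2\d r=\delta^{1/2}$ or $\int_s^\sigma|\zeta|^2\d r=\ell^2\delta^{-1/4}$, capped at $s+t$. We have $E\int|\zeta|^2\d r\le\ell^2$. So Markov's inequality and \eqref{eq:entropy} give $P'(\sigma<s+t)\le3\delta^{1/4}$. Moreover $\mathcal M_\sigma=\mathcal M'_\sigma$ if $\sigma=s+t$, and $|\int_s^\sigma\zeta h\,\d r|^2\le\ell^2\delta^{1/4}$. Hence
\[
E'\int_s^\sigma|\zeta-\zeta'|^2\,\d r\le E'\Big|\mathcal M_\sigma-\mathcal M'_\sigma+\int_s^\sigma\zeta h\,\d r\Big|^2\le C\ell^2\delta^{1/4}.
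\]
Using \eqref{eq:entropy} once more, we get $|\varphi^b(z)-\varphi^{b'}(z)|\le Ct^\theta\delta^{1/8}\le t^{-2c}$.
\end{proof}

\section{The forward component $X$}\label{sc:forward}

\subsection{The induction hypothesis and its consequences}
Under $P_z$ we write $X^v_r=X_{s+r}-y-vr$. Put
\[
t_{n+1}=\lceil t_n^a\rceil\,t_n,\qquad \ell_n=t_n^{1/2+\theta},\qquad I_n=[t_n^{1+a},t_n^{1+4a}].
\]
Consecutive intervals $I_n$ overlap, and $t_{n+1}\in I_n$. Let $\chi_n$ be the nearest-point projection onto the closed ball of radius $\ell_n$ about $0$.

\begin{definition}
We say that $(H_n)$ holds if there are a vector $v_n$ and a symmetric matrix $\Sigma_n$, with $|\Sigma_n-I|\le1/2$, such that the following is true. Outside an event of probability $t_n^{-K}$, for all $z\in Q$ and with $\Xi_n=\chi_n(X^{v_n}_{t_n})$,
\begin{gather}
P_z\Big(\sup_{r\le t_n}|X_r^{v_n}|>\ell_n\Big)\le t_n^{-K},\label{eq:H1}\\
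|E_z\Xi_n|\le t_n^{1/2-c/2},\qquad |E_z\Xi_n^{\otimes2}-t_n\Sigma_n|\le t_n^{1-c/2}.\label{eq:H2}
\end{gather}
\end{definition}

Assume $(H_n)$. Let $\mathcal G_n$ be the event that $\Omega_{t_n}$ occurs and that \eqref{eq:H1} and \eqref{eq:H2} hold for all $|z|\le t_n^3$. By stationarity,
\begin{equation}\label{eq:Gn}
\PP(\mathcal G_n^c)\le Ct_n^{3(d+1)-K}\le t^{-K/2}\qquad\text{for }t\in I_n .
\end{equation}

Consider an environment in $\mathcal G_n$, a time $t\in I_n$ and a point $|z|\le t^2$. Put $M=\lfloor t/t_n\rfloor$, so that $M\le t_n^{c/2}$. Define the block increments
\[
\xi_i=\chi_n\big(X^{v_n}_{it_n}-X^{v_n}_{(i-1)t_n}\big),
\]
and let $E_{i-1}$ denote conditional expectation at time $s+(i-1)t_n$. By the Markov property and Lemma \ref{lm:crude}(ii), the following hold outside an event of $P_z$-probability $(M+1)t_n^{-K}+e^{-t}\le t^{-K/2}$.
\begin{itemize}
\item[(B1)] For $r\le t$ we have $|X^{v_n}_r-\sum_{i\le r/t_n}\xi_i|\le\ell_n$. The difference vanishes at multiples of $t_n$.
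\item[(B2)] For $i\le M$ we have $|E_{i-1}\xi_i|\le t_n^{1/2-c/2}$ and $|E_{i-1}\xi_i^{\otimes2}-t_n\Sigma_n|\le t_n^{1-c/2}$.
\end{itemize}

\begin{lemma}\label{lm:clt}
Assume $(H_n)$. On $\mathcal G_n$, for $t\in I_n$, $|z|\le t^2$, $g\in C^3_b(\R^d)$ and $x\in\R^d$,
\begin{gather}
P_z\Big(\sup_{r\le t}|X_r^{v_n}|>t^{1/2+\theta-a\theta/2}\Big)\le t^{-K/3},\label{eq:tail}\\
\big|E_zg(X^{v_n}_t/\sqrt t)-Eg(\Sigma_n^{1/2}W_1)\big|\le t^{-a/4}\|g\|_{C^3},\label{eq:lind}\\
P_z\big(|X_{s+t}-x|\le t^{1/2-\mu}\big)\le Ct^{-d\mu}.\label{eq:ball}
\end{gather}
\end{lemma}

\begin{proof}
By Azuma's inequality, the partial sums of $\xi_i-E_{i-1}\xi_i$ stay below $\ell_n\sqrt M\log t$, except with probability $t^{-K}$. When this and (B1), (B2) hold,
\[
\sup_{r\le t}|X^{v_n}_r|\le\ell_n\sqrt M\log t+Mt_n^{1/2-c/2}+\ell_n\le3\sqrt t\,t_n^\theta\log t .
\]
Since $t_n\le t^{1-3a/4}$, this gives \eqref{eq:tail}.

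For \eqref{eq:lind} we use Lindeberg's method. In $g(t^{-1/2}\sum_{i\le M}\xi_i)$, replace $\xi_M,\dots,\xi_1$ in turn by independent centred Gaussian vectors of covariance $t_n\Sigma_n$. By Taylor's formula and (B2), each replacement changes the expectation by at most
\[
C\|g\|_{C^3}\big(t_n^{1/2-c/2}t^{-1/2}+t_n^{1-c/2}t^{-1}+\ell_n^3t^{-3/2}+t^{-K/2}\big).
\]
The total error is at most $C\|g\|_{C^3}(t_n^{-c/4}+t_n^{3\theta-a/2})$. By (B1), the incomplete last block adds at most $C\|g\|_{C^3}t_n^{\theta-a/2}$. All these terms are at most $C\|g\|_{C^3}t_n^{-3a/8}$, which gives \eqref{eq:lind}.

For \eqref{eq:ball}, apply \eqref{eq:lind} to a bump function of radius $2t^{-\mu}$, and note that $3\mu-a/4=-d\mu$.
\end{proof}

\begin{lemma}\label{lm:heat}
If $(H_0),\dots,(H_n)$ hold, then \eqref{eq:Pi} holds for $t=t_{n+1}$.
\end{lemma}

\begin{proof}
For $u\le u_0$ the bound is trivial, by the choice of $C_*$. Let $u_0<u\le2t_{n+1}$ and put $s_k=(u/2)^{\rho^k}$ for $0\le k<k_0$. Each $s_k$ lies in some $I_{n_k}$ with $n_k\le n$, and $s_k^K\ge(u/2)^{20d}$. Apply \eqref{eq:Gn} to $Cu^{2(d+1)}$ translates. Outside an event of probability $u^{-d}$, the event $\Omega_u$ then occurs, and \eqref{eq:tail} and \eqref{eq:ball} hold with $t=s_k$ for all $k<k_0$ and all $|z|\le u^2$. Fix such an environment.

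Let $r\in[u,2u]$. Put $r_0=r-\sum_ks_k$, which is nonnegative, and $r_{k+1}=r_k+s_k$. Define
\[
N_k=\sup_xP_0\big(|X_{r_{k+1}}-x|\le s_k^{1/2-\mu}\big),\qquad N_{-1}=1 .
\]
We apply the Markov property at time $r_k$. If $X_{r_k}$ is within distance $s_k^{1/2-\mu}+s_k^{1/2+\theta}$ of $x-v_{n_k}s_k$, we use \eqref{eq:ball}. Otherwise we use \eqref{eq:tail}. For $k\ge1$ this distance is at most $s_{k-1}^{1/2-\mu}$, because $\rho(1/2+\theta)\le1/2-\mu-\theta$. With Lemma \ref{lm:crude}(ii) we obtain
\[
N_k\le Cs_k^{-d\mu}N_{k-1}+s_k^{-K/3}+e^{-u}.
\]
Iterating gives
\[
\Pi(u)\le Cu^{-d\mu(1-\rho^{k_0})/(1-\rho)}+u^{-d}.
\]
The lemma follows from \eqref{eq:choice}.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{pr:ind}
Property $(H_n)$ holds for all $n$, with $v_0=0$, $\Sigma_0=I$ and
\begin{equation}\label{eq:flow}
|v_{n+1}-v_n|\le3t_n^{-1/2-c/2},\qquad|\Sigma_{n+1}-\Sigma_n|\le t_n^{-c/4}.
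\end{equation}
\end{proposition}

\begin{proof}
Since $t_0$ is large, Brownian motion satisfies \eqref{eq:H1} and \eqref{eq:H2} for $n=0$ with strict inequalities. By Lemma \ref{lm:crude}(i), $\sup_z|b(z)|/\log(2+|z|)\le C\ep t_0^K$ outside an event of probability $t_0^{-K}$. So $(H_0)$ follows from \eqref{eq:entropy} if $\ep_0$ is small.

Assume the statement up to $n$, and put $t=t_{n+1}=Mt_n$. By Lemma \ref{lm:heat}, Theorem \ref{th:conc} applies at scale $t$. We use it for at most $1+d+d^2$ observables, and we also require $\Omega_t$. The exceptional events have total probability at most $t^{-K}$. Fix one \emph{reference environment} in $\mathcal G_n$ that avoids them. It serves only to estimate the deterministic numbers provided by the theorem, so the failure probabilities at earlier scales do not accumulate.

\emph{Step 1: displacement.} Let $\ell'=8t^{1/2+\theta-a\theta/2}$ and consider
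\[
\varphi(z)=E_z\min\Big\{1,\ \sup_{r\le t}|X_r^{v_n}|/\ell'\Big\}.
\]
This is an observable by Lemma \ref{lm:obs}(i). In the reference environment, \eqref{eq:tail} gives $\varphi(0)\le1/7$. So its number $m$ is at most $1/6$. Outside the exceptional events we conclude that
\[
P_z\Big(\sup_{r\le t}|X_r^{v_n}|\ge\ell'\Big)\le\frac14\qquad\text{for }|z|\le t^3 .
\]
Apply the strong Markov property at the successive times at which $X^{v_n}$ has moved by $\ell'$. With Lemma \ref{lm:crude}(ii), this gives $P_z(\sup_{r\le t}|X^{v_n}_r|\ge j\ell')\le4^{-j}+e^{-t}$ for $z\in Q$. Taking $j=\lceil K\log t\rceil$, we get
\begin{equation}\label{eq:fresh}
P_z\Big(\sup_{r\le t}|X_r^{v_n}|>\ell_{n+1}/2\Big)\le t^{-K}\qquad\text{for }z\in Q.
\end{equation}

\emph{Step 2: mean and covariance.} Let $U=\chi_{n+1}(X_t^{v_n})$. Lemma \ref{lm:obs}(i) applies to the functionals $\frac12+U_i/(2\ell_{n+1})$ and $\frac12+U_iU_j/(2\ell_{n+1}^2)$. So there are a deterministic vector $\mathbf m$ and a deterministic symmetric matrix $S$ such that, outside the exceptional events,
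\begin{equation}\label{eq:mS}
|E_zU-\mathbf m|\le Ct^{1/2+\theta-c},\qquad|E_zU^{\otimes2}-S|\le Ct^{1+2\theta-c}\qquad\text{for }z\in Q.
\end{equation}
In the reference environment, $U=\sum_{i\le M}\xi_i$ except with $P_0$-probability $2t^{-K/2}$, and both sides are bounded by $t$. By (B2) and $|\xi_i|\le\ell_n$,
\[
|E_0U|\le2Mt_n^{1/2-c/2},\qquad|E_0U^{\otimes2}-t\Sigma_n|\le CM^2t_n^{1+\theta-c/2}.
\]
Define
\[
v_{n+1}=v_n+\mathbf m/t,\qquad\Sigma_{n+1}=(S-\mathbf m^{\otimes2})/t .
\]
Since $M\le2t_n^{c/8}$, the preceding bounds give \eqref{eq:flow} and $|\mathbf m|\le\sqrt t$. In particular $|\Sigma_{n+1}-I|\le\sum_kt_k^{-c/4}\le1/2$.

Now \eqref{eq:fresh} implies \eqref{eq:H1} at level $n+1$. It also shows that $\Xi_{n+1}=U-\mathbf m$ except with $P_z$-probability $t^{-K}$. So \eqref{eq:mS} implies \eqref{eq:H2} at level $n+1$.
\end{proof}

\subsection{The invariance principle}

\begin{theorem}\label{th:forward}
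There is $\ep_0>0$, depending only on $d,p,q$, with the following property. Let the Standing Assumption hold with $\ep\le\ep_0$. Then there are a deterministic vector $v$ and a deterministic positive definite matrix $\Sigma$ such that, for almost every environment:
\begin{itemize}
\item[(i)] Whenever $t\to\infty$ and $|z_t|\le t^2$, the law of $(X^v_{rt}/\sqrt t)_{0\le r\le1}$ under $P_{z_t}$ converges weakly on $C([0,1];\R^d)$ to that of $\Sigma^{1/2}W$.
\item[(ii)] For all large $t$, all $|z|\le t^2$ and all $g\in C_b^3(\R^d)$,
\[
\big|E_zg(X_t^v/\sqrt t)-Eg(\Sigma^{1/2}W_1)\big|\le2t^{-a/4}\|g\|_{C^3}.
\]
\item[(iii)] $X_t/t\to v$, $P_0$-almost surely.
\end{itemize}
If the field $-b(t,-x)$ has the same law as $b$, then $v=0$.
\end{theorem}

\begin{proof}
By \eqref{eq:flow}, the limits $v=\lim v_n$ and $\Sigma=\lim\Sigma_n$ exist, and $\Sigma\ge I/2$. Moreover
\begin{equation}\label{eq:limits}
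|v-v_n|\le4t_n^{-1/2-c/2},\qquad|\Sigma-\Sigma_n|\le2t_n^{-c/4}.
\end{equation}
In particular $\sqrt t\,|v-v_n|\le4t_n^{-c/4}$ for $t\in I_n$. By \eqref{eq:Gn} and the Borel--Cantelli lemma, almost surely $\mathcal G_n$ occurs for all large $n$. Fix such an environment, and for large $t$ choose $n$ with $t\in I_n$.

Part (ii) follows from \eqref{eq:lind} and \eqref{eq:limits}. Part (iii) follows from \eqref{eq:tail} and the Borel--Cantelli lemma along powers of $2$.

For (i), consider the martingale
\[
r\mapsto t^{-1/2}\sum_{i\le rt/t_n}(\xi_i-E_{i-1}\xi_i).
\]
Its jumps are at most $2t_n^{\theta-a/2}$, which tends to $0$. By (B2), its predictable quadratic variation tends to $r\Sigma$ in probability. So it converges to $\Sigma^{1/2}W$, by the martingale central limit theorem \cite[Theorem 7.1.4]{EK}. By (B1), (B2) and \eqref{eq:limits}, its uniform distance from $X^v_{rt}/\sqrt t$ tends to $0$ in probability.

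Under the stated symmetry, (iii) also holds with $-v$ in place of $v$. Hence $v=0$.
\end{proof}

\section{The limit of FBSDE \eqref{eq:FBSDE}}\label{sc:FBSDE}

\subsection{The law of the martingale integrand}
The process $Z^\eta$ oscillates on the microscopic scale, and the driver sees these oscillations. We first identify their law. Under $P_z$, write $\Xi_n=E_z\Xi_n+\int_s^{s+t_n}\zeta^n_r\,\d W_r$. Define a probability measure $\nu_{n,z}$ on $\R^{d\times d}$ by
\[
\nu_{n,z}(g)=\frac1{t_n}E_z\int_s^{s+t_n}g(\zeta^n_r)\,\d r .
\]

\begin{lemma}\label{lm:nu}
There is a deterministic probability measure $\nu$, with finite second moment, such that almost surely $\nu_{n,z}\to\nu$ in the $1$-Wasserstein distance, uniformly in $|z|\le t_n^3$.
\end{lemma}

\begin{proof}
Let $g:\R^{d\times d}\to[0,1]$ be $1$-Lipschitz. By Lemmas \ref{lm:obs}(ii) and \ref{lm:heat} and Theorem \ref{th:conc}, there are numbers $m_n(g)$ such that almost surely, for large $n$,
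\[
|\nu_{n,z}(g)-m_n(g)|\le t_n^{-c}\qquad\text{for all }|z|\le t_n^3 .
\]

To compare consecutive scales, use the block increments with $t=t_{n+1}$ and $z=0$. For large $n$, (B1) and \eqref{eq:H1} show that $\Xi_{n+1}=\sum_{i\le M}\xi_i-t(v_{n+1}-v_n)$ except with probability $2t^{-K/2}$. By (B2) and \eqref{eq:flow},
\[
\Big\|\Xi_{n+1}-\sum_{i\le M}(\xi_i-E_{i-1}\xi_i)\Big\|_{L^2(P_0)}\le5Mt_n^{1/2-c/2}\le\sqrt t\,t_n^{-c/4}.
\]
By It\^o's isometry, this also bounds the $L^2(P_0\otimes\d r)$ distance between $\zeta^{n+1}$ and the concatenation of the integrands $\zeta^n$ of the $M$ blocks. The Markov property then gives $|m_{n+1}(g)-m_n(g)|\le Ct_n^{-c/4}$. So $m_n(g)$ converges.

On $\mathcal G_n$, the measures $\nu_{n,z}$ with $|z|\le t_n^3$ have second moment at most $2d$, by \eqref{eq:H2}. The set of such measures is compact for the $1$-Wasserstein distance. It remains to let $g$ run through a countable family that determines measures.
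\end{proof}

\subsection{Feynman-Kac representation formula}
The process $Y$ takes values in $\R^{d'}$, for any $d'\ge1$.

\begin{assumption}\label{as:f}
The function $\Phi:\R^d\to\R^{d'}$ is bounded and continuous. The driver $f:[0,T]\times\R^d\times\R^{d'}\times\R^{d'\times d}\to\R^{d'}$ is uniformly Lipschitz in its last two variables, and $f(\cdot,\cdot,0,0)$ is bounded. For a bounded modulus of continuity $\varsigma$,
\[
|f(t,x,Y,Z)-f(t',x',Y,Z)|\le\varsigma(|t-t'|+|x-x'|)\,(1+|Y|+|Z|).
\]
\end{assumption}

Take $v$ and $\Sigma$ from Theorem \ref{th:forward} and $\nu$ from Lemma \ref{lm:nu}. Define $b_\eta$ and $\bar f$ by \eqref{eq:beta} and \eqref{eq:fbar}. Then $\bar f$ also satisfies Assumption \ref{as:f}. The limiting system is
\begin{equation}\label{eq:limitFBSDE}
\left\{\begin{array}{l}
\bar X_s=x+\Sigma^{1/2}(W_s-W_t),\\[3pt]
\bar Y_s=\Phi(\bar X_T)+\int_s^T\bar f(r,\bar X_r,\bar Y_r,\bar Z_r)\,\d r-\int_s^T\bar Z_r\,\d\bar X_r,\qquad s\in[t,T].
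\end{array}\right.
\end{equation}
Both \eqref{eq:FBSDE} and \eqref{eq:limitFBSDE} have unique square-integrable strong solutions \cite[Theorem 2.1]{EPQ}. The function $\bar u(t,x)=\bar Y_t$ is the probabilistic solution of
\[
\partial_t\bar u+\tfrac12\Sigma:\nabla^2\bar u+\bar f(t,x,\bar u,\nabla\bar u)=0,\qquad\bar u(T)=\Phi .
\]

\begin{theorem}\label{th:FK}
Let the Standing Assumption hold with $\ep\le\ep_0$. For almost every environment, for all $\Phi$ and $f$ satisfying Assumption \ref{as:f} and all $(t,x)\in[0,T]\times\R^d$,
\[
\lim_{\eta\to0}u^\eta(t,x)=\bar u(t,x).
\]
\end{theorem}

\begin{proof}
Fix an environment for which $\mathcal G_n$ occurs for all large $n$ and the conclusion of Lemma \ref{lm:nu} holds. Let $t<T$. Constants may now depend on $T$ and $f$.

We use the stability estimate \cite[Proposition 2.1]{EPQ}. If a pair solves a Lipschitz BSDE up to an error $\delta_1$ in the terminal value and an error $\delta_2(r)$ in the driver, then its initial value differs from that of the exact solution by at most
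\begin{equation}\label{eq:stab}
C\Big(E|\delta_1|^2+E\int_t^T|\delta_2(r)|^2\,\d r\Big)^{1/2}.
\end{equation}
The same bound holds for the distance between the two pairs in $L^2(P\otimes\d r)$.

\emph{Step 1: a smooth approximate solution.} By \cite[Theorem 4.1]{EPQ}, $\bar f(r,\bar X_r,\bar Y_r,\bar Z_r)$ is a deterministic function of $(r,\bar X_r)$. Approximate this function and $\Phi$, in $L^2$ along $\bar X$, by smooth compactly supported functions. Solve the linear heat equation with these data. Given $\delta>0$, estimate \eqref{eq:stab} shows that this produces a function $U\in C_b^\infty([0,T]\times\R^d)$ with
\begin{equation}\label{eq:approx}
E|U(T,\bar X_T)-\Phi(\bar X_T)|^2+E\int_t^T|e(r,\bar X_r)|^2\,\d r\le\delta^2,
\end{equation}
where
\[
e=\partial_rU+\tfrac12\Sigma:\nabla^2U+\bar f(\cdot,\cdot,U,\nabla U).
\]
The function $e$ is bounded and continuous. By \eqref{eq:stab}, $|U(t,x)-\bar u(t,x)|\le C\delta$.

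\emph{Step 2: an approximate solution of \eqref{eq:FBSDE}.} We realize $X^\eta_r$ as $\eta(X_{r/\eta^2}-vr/\eta^2)$, where $X$ solves \eqref{eq:SDE} from the point $z=(t/\eta^2,x/\eta+vt/\eta^2)$. Put $t_\eta=(T-t)/\eta^2$ and choose $n$ with $t_\eta\in I_n$. For small $\eta$ we have $|z|\le t_\eta^2$, so (B1) and (B2) apply with time $t_\eta$. The random variables below have fourth moments $O(t_\eta)$, by the Burkholder--Davis--Gundy inequality. So the exceptional event, of probability $t_\eta^{-K/2}$, contributes $o(1)$ to all second moments.

In macroscopic time the blocks have length $h=\eta^2t_n$, and
\[
(T-t)t_n^{-c/2}\le h\le(T-t)t_n^{-a}.
\]
Let $\underline r$ be the starting time of the block containing $r$. Let $\zeta_r$ be the concatenation of the integrands $\zeta^n$ of the blocks, in macroscopic time. The integral of $\zeta\,\d W$ over block $i$ is then $\eta(\xi_i-E_{i-1}\xi_i)$. Define
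\begin{align*}
\widehat Z_r&=\nabla U(\underline r,X^\eta_{\underline r})\,\zeta_r,\qquad
F_r=f\big(\underline r,X^\eta_{\underline r},U(\underline r,X^\eta_{\underline r}),\widehat Z_r\big),\\
\widehat Y_s&=U(t,x)+\int_t^s\widehat Z_r\,\d W_r-\int_t^s\big(F_r-e(\underline r,X^\eta_{\underline r})\big)\,\d r .
\end{align*}
We claim that
\begin{equation}\label{eq:close}
\sup_{t\le s\le T}E|\widehat Y_s-U(s,X^\eta_s)|^2\to0\qquad\text{as }\eta\to0 .
\end{equation}

The increment of $X^\eta$ over block $i$ is $\eta\xi_i+\eta t_n(v_n-v)$. By (B2) and \eqref{eq:limits}, it has size at most $2h^{1/2}t_n^\theta$, conditional mean $O(h^{1/2}t_n^{-c/2})=o(h)$, and conditional second moment $h\Sigma+o(h)$. Expand $U$ to second order on each of the $O(1/h)$ blocks. The centred quadratic terms form a martingale of variance $O(ht_n^{4\theta})=o(1)$. The Taylor remainders sum to $O(h^{1/2}t_n^{3\theta})=o(1)$. An incomplete block contributes $o(1)$ in $L^2$. Thus, in $L^2$ and uniformly in $s$,
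\[
U(s,X_s^\eta)=U(t,x)+\int_t^s\widehat Z_r\,\d W_r+\int_t^s\big(\partial_rU+\tfrac12\Sigma:\nabla^2U\big)(\underline r,X^\eta_{\underline r})\,\d r+o(1).
\]
By Lemma \ref{lm:nu}, the integral of $F_r$ over a block has conditional mean
\[
h\,\bar f(\cdot,\cdot,U,\nabla U)(\underline r,X^\eta_{\underline r})+o(h),
\]
uniformly over the blocks. By \eqref{eq:H2}, its conditional second moment is $O(h^2)$. So the centred block integrals form a martingale of variance $O(h)$. With the definition of $e$, this proves \eqref{eq:close}.

\emph{Step 3: conclusion.} The pair $(\widehat Y,\widehat Z)$ solves the backward equation in \eqref{eq:FBSDE} up to the errors
\[
\delta_1=\widehat Y_T-\Phi(X_T^\eta),\qquad\delta_2(r)=F_r-f(r,X_r^\eta,\widehat Y_r,\widehat Z_r)-e(\underline r,X^\eta_{\underline r}).
\]
The quantity $E\int|\widehat Z_r|^2\d r$ stays bounded. So \eqref{eq:close}, (B1) and Assumption \ref{as:f} show that $F_r-f(r,X_r^\eta,\widehat Y_r,\widehat Z_r)\to0$ in $L^2(P\otimes\d r)$. By Theorem \ref{th:forward}(i), $X^\eta$ converges in law to $\bar X$. Hence \eqref{eq:stab}, \eqref{eq:approx} and \eqref{eq:close} give
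\[
\limsup_{\eta\to0}|u^\eta(t,x)-U(t,x)|\le C\delta .
\]
The constant does not depend on $\delta$, which is arbitrary. This completes the proof.
\end{proof}

\begin{remark}
For the homogeneous Gaussian distributions $\mathsf b$ of the Introduction, the field $\varrho*\mathsf b$ has covariance $O((1+|x|)^{-2\beta})$. So Theorems \ref{th:forward} and \ref{th:FK} apply for every $\beta\in(1,d/2]$ and small $\lambda$. The limits are deterministic. Hence the convergence also holds, in probability and in the moving frame, for the regularizations $\lambda\eta^{\beta-1}\varrho_\eta*\mathsf b$ of a single realization of $\mathsf b$.
\end{remark}

\end{document}
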